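\documentclass{article}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem{question}{Question}
\newtheorem*{question*}{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\ncl}[1]{\langle\langle #1\rangle\rangle}
\title{Property (T) in random quotients of finitely generated groups at densities above $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an arbitrary infinite finitely generated group, and let $B_l$ be the ball of radius $l$ in a word metric. We prove that for every $d>1/4$, killing $|B_l|^d$ random elements of $B_l$, or of an annulus of outer radius $l$ and width at least $2$, gives a group with Property (T) with probability tending to $1$. If $G$ has exponential growth, the elements may also be drawn from the sphere. If $G$ is non-elementary hyperbolic, then $C|B_l|^{1/4}/l$ elements suffice, so the conclusion also holds at $d=1/4$. Property (T) was previously known for random quotients of hyperbolic groups at $d>1/3$ (Ashcroft), and of free groups at $d>1/4$ (Oppenheim).
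\end{abstract}

\section{Introduction}

Gromov \cite[\S4.5C]{Gro87} and Ollivier \cite[\S IV.c]{Oll05} asked when adding long random relators to a hyperbolic group produces Property (T). The problem makes sense for any infinite group $G$ with a finite symmetric generating set $S$. Write $B_l$ and $S_l$ for the ball and sphere of radius $l$, and $\h=\lim_l\frac1l\log|B_l|$ for the growth rate. For $0\leq\omega\leq l$, let
$$\Ann_{l,\omega}=\{g\in G\;:\;l-\omega\leq|g|\leq l\}.$$
Thus $\omega=0$ gives the sphere and $\omega=l$ the ball. We denote by $G(l,\omega,N)$ the random group $G/\ncl{r_1,\dots,r_N}$, where the $r_i$ are independent and uniform in $\Ann_{l,\omega}$. It has \emph{density} $d$ if $N=\lceil|B_l|^d\rceil$.

\begin{question*}
For which groups $G$ and densities $d$ does $G(l,\omega,N)$ have Property (T) with probability tending to $1$?
\end{question*}

Ashcroft \cite{Ash22a} proved that it does when $G$ is non-elementary hyperbolic, $d>1/3$, and $\omega$ tends slowly to infinity. He also obtained the width $\omega=2$ under an aperiodicity assumption on the automatic structure of $G$. We lower the density to $1/4$ and remove the hypothesis on the group.

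\begin{theoremalph}\label{thm:A}
Let $G$ be an infinite group with a finite symmetric generating set, let $d>1/4$, and let $N=N(l)\geq|B_l|^d$.
\begin{enumerate}[label=\roman*)]
\item For any widths $2\leq\omega(l)\leq l$, the group $G(l,\omega,N)$ has Property (T) with probability tending to $1$ as $l\to\infty$.
\item If $G$ has exponential growth, the same holds for any widths $0\leq\omega(l)\leq l$.
\end{enumerate}
\end{theoremalph}

For hyperbolic groups we can reach density $1/4$, with a factor of $l$ to spare.

\begin{theoremalph}\label{thm:B}
Let $G$ be a non-elementary hyperbolic group with a finite symmetric generating set $S$. There is a constant $C=C(G,S)$ such that, if $0\leq\omega(l)\leq l$ and
$$N\geq C\,\frac{e^{\h l/4}}{l},$$
then $G(l,\omega,N)$ has Property (T) with probability tending to $1$ as $l\to\infty$. In particular, this holds at every density $d\geq1/4$.
\end{theoremalph}

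Both theorems remain true for a uniformly random set of $N$ distinct relators: such a set can be obtained by enlarging $\{r_1,\dots,r_N\}$, and (T) passes to quotients. Each of them therefore contains Theorems A and B of \cite{Ash22a}, where there are $e^{\h ld}$ relators. They also give the extension to spheres suggested there, with no aperiodicity assumption. Theorem \ref{thm:A} applies, for instance, to relatively hyperbolic groups and mapping class groups with arbitrary finite generating sets. For amenable groups it says that the quotient is finite. Behind part i) is an estimate that is uniform over all groups with a given number of generators: $Cl^5|B_l|^{1/4}$ relators are enough (Theorem \ref{thm:uniform}).

Most earlier work concerns the classical density model, in which $G$ is free, $S$ comes from a basis, and the relators are cyclically reduced words of length $l$. There, Property (T) for $d>1/3$ is due to \.Zuk \cite{Zuk03} and Kotowski--Kotowski \cite{KK13} (see also \cite{Ash23}). Oppenheim \cite{Opp26} recently extended this to $d>1/4$, together with fixed point properties on Banach spaces. He cuts each relator into four pieces, and combines expansion of the resulting graphs with a computation for harmonic cocycles that relies on the first letters of reduced words. Four pieces are also the source of our constant $1/4$. However, our argument uses neither harmonicity nor independence of the pieces, which is why it applies to every group.

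We prove no lower bounds here. In the classical model, Property (T) fails for $d<1/5$ \cite{OW11}, for $d<5/24$ \cite{MP15}, for $d<3/14$ \cite{Mon21}, and, according to the preprint \cite{Ash22b}, for all $d<1/4$. So no constant smaller than $1/4$ should be expected in a statement covering free groups. If $G$ is non-elementary hyperbolic with harmless torsion, then Ollivier \cite{Oll04} showed that random quotients by elements of $S_l$ are infinite and hyperbolic for $d<1/2$. Theorem \ref{thm:B} then produces infinite hyperbolic Kazhdan groups throughout $1/4\leq d<1/2$. Our results leave two boundary cases open.

\begin{question}
Does Theorem \ref{thm:A} hold at $d=1/4$ for every $G$? Does it hold for $\omega\leq1$ when $G$ has subexponential growth?
\end{question}

\subsection{The structure of the paper}
The idea is as follows. Cut a uniform element of $S_{l-1}$ into two halves, $uv^{-1}$. For each $s\in S\cup\{1\}$, a substantial proportion of the relators are samples of $suv^{-1}$. Let the quotient act isometrically on a Hilbert space, and pick a point $o$. The sample averages of $su\cdot o$ and $v\cdot o$ are equal. Above density $1/4$, these sample averages are close to the true averages, simultaneously for all actions. Hence $s\cdot\E[u\cdot o]$ is close to $\E[v\cdot o]$ for every $s\in S\cup\{1\}$, and so $\E[u\cdot o]$ is almost fixed.

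Section \ref{sec:actions} reduces estimates for affine actions to estimates for representations, and Section \ref{sec:criterion} gives our criterion for Property (T). In Section \ref{sec:geodesics} we find ways to modify geodesics without changing their length. This is needed only for Theorem \ref{thm:A} ii) and Theorem \ref{thm:B}. Section \ref{sec:sums} contains the probabilistic estimates, and Section \ref{sec:proofs} the proofs of the main theorems.

\subsection{Some notation}
Throughout, $G$ is infinite and $S$ is finite, symmetric and ordered. We identify an element of $G$ with its \emph{shortlex} word, the lexicographically first geodesic word representing it. Subwords of shortlex words are shortlex. We write \emph{a.a.s.} for `with probability tending to $1$ as $l\to\infty$'. We will use the inequalities
\begin{equation}\label{eq:growth}
|B_{l+1}|\leq(|S|+1)|B_l|,\qquad |B_l|\leq(2l+1)|S_l|.
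\end{equation}
For the second (cf. \cite{Zuk00}), take a geodesic $1=\gamma_0,\dots,\gamma_{2l}$. If $x\in B_l$, then $|x\gamma_0|\leq l\leq|x\gamma_{2l}|$, so $x\in S_l\gamma_t^{-1}$ for some $t$.

\section{Affine actions and norms}\label{sec:actions}

By an \emph{action} we mean an affine isometric action on a real Hilbert space, and we denote its linear part by $\pi$. Actions of quotients of $G$ are viewed as actions of $G$. For a point $o$ and a finite set $T\subseteq G$, put
$$\delta_T(o)=\max_{g\in T}\|g\cdot o-o\|,\qquad\delta(o)=\delta_S(o).$$
Let $b_o(g)=g\cdot o-o$, and extend $b_o$ linearly to the group algebra $\R[G]$. If $u$ is a random element of $B_n$, then
$$\|\E[u\cdot o]-o\|\leq n\delta(o),\qquad g\cdot\E[u\cdot o]=\E[gu\cdot o]\quad(g\in G).$$

For $\xi\in\R[G]$, let $\|\xi\|_1=\sum_g|\xi(g)|$, and let $\|\xi\|_{\max}$ be the supremum of $\|\pi(\xi)\|$ over all orthogonal representations $\pi$ of $G$. To compare $b_o$ with this norm, we split the Fox derivatives of a word according to position. If $g$ has shortlex word $s_1\cdots s_n$, then for $t\geq0$ and $s\in S$ we set
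$$\partial_{t,s}g=\begin{cases}s_1\cdots s_t&\text{if }t<n\text{ and }s_{t+1}=s,\\0&\text{otherwise.}\end{cases}$$
This extends to a linear map on $\R[G]$ that does not increase $\|\cdot\|_1$, and whose values are supported in $B_t$.

\begin{lemma}\label{lem:fox}
If $\xi\in\R[G]$ is supported in $B_n$, then for every action of $G$ and every point $o$,
$$\|b_o(\xi)\|\leq\delta(o)\sum_{t=0}^{n-1}\sum_{s\in S}\|\partial_{t,s}\xi\|_{\max}.$$
\end{lemma}
\begin{proof}
We have $s_1\cdots s_{t+1}\cdot o-s_1\cdots s_t\cdot o=\pi(s_1\cdots s_t)b_o(s_{t+1})$. Summing over $t$ and using linearity gives $b_o(\xi)=\sum_{t,s}\pi(\partial_{t,s}\xi)b_o(s)$.
\end{proof}

\section{An averaging criterion for Property (T)}\label{sec:criterion}

By the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV08}, a countable group has Property (T) if and only if each of its actions has a fixed point. We find fixed points by repeated averaging, in the spirit of \cite{Gro03,Sil03}.

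\begin{lemma}\label{lem:criterion}
Let $T$ be a finite set generating a finite index subgroup of $G$. There is $\epsilon_T\in(0,1/2]$ with the following property. Let $\Gamma$ be a quotient of $G$, and let $L>0$. Suppose that for every action of $\Gamma$ and every point $o$, there is a point $q$ with
$$\|q-o\|\leq L\delta(o),\qquad\delta_T(q)\leq\epsilon_T\delta(o).$$
Then $\Gamma$ has Property (T). We may take $\epsilon_S=1/2$.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_m$ represent the left cosets of $\langle T\rangle$. For $s\in S$, write $sg_i=g_{\sigma_s(i)}h_{s,i}$, where $\sigma_s$ is a permutation and $h_{s,i}\in\langle T\rangle$. Let $K\geq1$ bound the lengths of the $h_{s,i}$ as words in $T^{\pm1}$, and set $\epsilon_T=1/(2K)$. If $T=S$, take $g_1=1$ and $K=1$.

Given $o$ and $q$, put $o'=\frac1m\sum_ig_i\cdot q$. For $s\in S$,
$$s\cdot o'-o'=\frac1m\sum_i\pi(g_{\sigma_s(i)})(h_{s,i}\cdot q-q),$$
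so $\delta(o')\leq K\delta_T(q)\leq\delta(o)/2$. Moreover, $\|o'-o\|\leq(L+\max_i|g_i|)\delta(o)$. Iterating $o\mapsto o'$ gives a Cauchy sequence, whose limit is fixed.
\end{proof}

\section{Geodesics in groups of exponential growth}\label{sec:geodesics}

Multiplying an element of $S_l$ by a generator will usually take it out of $S_l$. In this section we find modifications that preserve length and still generate a subgroup of finite index.

\subsection{Modifying the start of a geodesic}

\begin{lemma}\label{lem:ray}
Suppose that $\h>0$. There are a random geodesic ray $(x_t)_{t\geq0}$ with $x_0=1$, a number $t_0$, and a finite family of triples $(g_i,g_i',\beta_i)\in G\times G\times\mathbb Z$, such that:
\begin{enumerate}[label=\roman*)]
\item the elements $g_ig_i'^{-1}$ generate a finite index subgroup of $G$;
\item almost surely, $|g_i^{-1}x_t|=|g_i'^{-1}x_t|=t+\beta_i$ for all $i$ and all $t\geq t_0$;
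\item $\max_{g\in G}\PP(x_t=g)\leq e^{-\h t+o(t)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be the one-sided subshift of sequences $a=a_1a_2\cdots$ in $S$ whose finite subwords are all shortlex. Let $p(n)\leq|S_n|$ count the prefixes of length $n$ of elements of $X$. By K\"onig's lemma, for each $n$ there is an $m$ such that every shortlex word of length $n+m$ begins with one of these prefixes. Hence $|S_{jn+m}|\leq p(n)^j|S|^m$ for all $j$, and \eqref{eq:growth} gives $p(n)\geq e^{\h n}$. So $X$ has topological entropy $\h$. Being a subshift, it carries an ergodic invariant probability measure $\nu$ of entropy $\h$ (see \cite[Chapter 8]{Wal82}).

Call $a\in X$ \emph{special} if $sa\in X$ for at least two letters $s$. The conditional entropy of $a_1$ given $a_2a_3\cdots$ is $\h>0$, so the special sequences have positive measure. By ergodicity, almost every $a$ has infinitely many special tails. Fix such an $a$, and put $x_t=a_1\cdots a_t$.

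For $g\in G$, the integers $|g^{-1}x_t|-t$ are non-increasing in $t$ and at least $-|g|$. Let $\beta(g)$ be their eventual value. Then $\beta(x_n)=-n$, and $|\beta(gs)-\beta(g)|\leq1$ for $s\in S$. We claim that
$$H=\langle gg'^{-1}\;:\;\beta(g)=\beta(g')\rangle$$
has finite index. The coset $Hg$ depends only on $\beta(g)$. Writing $\Omega_n=Hx_n$, we therefore have
\begin{equation}\label{eq:neighbours}
\Omega_ns\in\{\Omega_{n-1},\Omega_n,\Omega_{n+1}\}\qquad(n\geq1,\ s\in S).
\end{equation}

Suppose that $n\geq1$ and that $a_{n+2}a_{n+3}\cdots$ is special, as witnessed by letters $s<s'$. Let $y=x_{n+1}s^{-1}$ and $y'=x_{n+1}s'^{-1}$. The words $sa_{n+2}\cdots a_t$ and $s'a_{n+2}\cdots a_t$ are shortlex and represent $y^{-1}x_t$ and $y'^{-1}x_t$, so $\beta(y)=\beta(y')=-n$. If $\beta(y's)=-n-1$, then for large $t$ some geodesic word for $y'^{-1}x_t$ begins with $s$. This is impossible, as its shortlex word begins with $s'$. Thus $\beta(y's)\in\{-n,-n+1\}$, and
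\begin{equation}\label{eq:fold}
\Omega_{n+1}=Hys=Hy's\in\{\Omega_{n-1},\Omega_n\}.
\end{equation}

Take two such indices $n<n'$, and let $\mathcal O=\{\Omega_n,\dots,\Omega_{n'}\}$. By \eqref{eq:fold}, $\Omega_{n'+1}\in\mathcal O$. So by \eqref{eq:neighbours}, $\Omega_js\in\mathcal O$ for all $s\in S$ and $n<j\leq n'$. The same is true for $j=n$, since either $\Omega_n=\Omega_{n+1}$ or $\Omega_{n-1}=\Omega_{n+1}\in\mathcal O$. Hence $\mathcal O$ contains every right coset of $H$, which proves the claim.

In particular, $H$ is generated by finitely many elements $g_ig_i'^{-1}$ with $\beta(g_i)=\beta(g_i')$. So for almost every $a$ there are triples and a natural number $t_0$ satisfying i) and the equalities in ii). There are only countably many choices of these data, so one choice works on a set $X'\subseteq X$ of positive measure.

By the Shannon--McMillan--Breiman theorem, the measures of the cylinders $[a_1\cdots a_t]$ satisfy $-\frac1t\log\nu[a_1\cdots a_t]\to\h$ almost everywhere. By Egorov's theorem, the convergence is uniform on some $X''\subseteq X'$ of positive measure. Choose $a$ according to $\nu$ conditioned on $X''$. Since $x_t$ determines the word $a_1\cdots a_t$, we obtain iii).
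\end{proof}

\subsection{Modifying the interior of a geodesic}\label{sec:automaton}

In this subsection $G$ is non-elementary hyperbolic. By Coornaert \cite{Coo93}, $|B_n|=O(e^{\h n})$. By Cannon \cite{Can84}, there is a finite directed graph $\Sigma$, with edges labelled by $S$ and every vertex reachable from a start vertex $z_0$, in which the paths from $z_0$ read precisely the shortlex words, each once. In particular, every path in $\Sigma$ reads a shortlex word.

As in \cite{GTT18,Ash22a}, we work in a strongly connected component $\mathcal C$ of $\Sigma$ whose adjacency matrix has spectral radius $e^{\h}$. Fix a vertex $z$ of $\mathcal C$. We need the following property, known as growth quasitightness.

\begin{theorem*}[Arzhantseva--Lysenok \cite{AL02}]
There is a constant $D$ such that, for each $g\in G$, the shortlex words having no subword in $B_DgB_D$ form a set of growth rate strictly less than $\h$.
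\end{theorem*}

It is known that the loops at $z$ generate a finite index subgroup of $G$; see \cite{GMM18,GTT18}, and also the notion of thickness in \cite{GTT20}. We refine this to ratios of loops of equal length.

\begin{lemma}\label{lem:loops}
There is an $m\geq1$ such that, if $A$ is the set of labels of loops of length $m$ at $z$, then $A^{-1}A$ generates a finite index subgroup of $G$.
\end{lemma}
\begin{proof}
Let $w$ label a non-trivial loop at $z$, and let $\mathcal L$ be the semigroup of labels of loops at $z$ whose length is divisible by $|w|$. The labels of paths in $\mathcal C$ have growth rate $\h$, so for each $g\in G$ some path in $\mathcal C$ has label in $B_DgB_D$. The lengths of loops at $z$ form a subgroup modulo $|w|$, so this path can be extended by boundedly many edges at each end to a loop with label in $\mathcal L$. Hence $G=\Phi\mathcal L\Phi$ for some finite set $\Phi$.

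Let
$$H=\langle a^{-1}a'\;:\;a,a'\in\mathcal L,\ |a|=|a'|\rangle,\qquad G_0=\langle H,w\rangle.$$
Every $a\in\mathcal L$ lies in $w^{|a|/|w|}H$. So $G=\Phi G_0\Phi$ is a finite union of cosets of conjugates of $G_0$, and $G_0$ has finite index by Neumann's lemma \cite{Neu54}. Since $w^{-1}a^{-1}a'w=(aw)^{-1}(a'w)$, we have $w^{-1}Hw\leq H$. The increasing union $H_\infty=\bigcup_{n\geq0}w^nHw^{-n}$ is therefore normal in $G_0$, and $G_0/H_\infty$ is generated by $w$.

Suppose that this quotient is infinite. Then there is a homomorphism $\chi:G_0\to\mathbb Z$ with $\chi(a)=|a|/|w|$ for $a\in\mathcal L$. Let $K$ be the commutator subgroup of the normal core of $G_0$. It is normal in $G$ and lies in $\ker\chi$, and it is infinite because $G$ contains a non-abelian free group. So there are $f,f'\in\Phi$ such that $faf'\in K$ for infinitely many $a\in\mathcal L$. Any two of these satisfy $a^{-1}a'\in K$, and so have the same length. This is impossible.

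Thus $H_\infty$ has finite index in $G$. It is then finitely generated, and so equals $w^nHw^{-n}$ for some $n$. Hence $H$ has finite index, and is generated by finitely many of the elements $a^{-1}a'$. Multiplying each pair $a,a'$ on the left by a power of $w$, we may arrange that all of them have the same length $m$.
\end{proof}

\section{The norm of some random sums}\label{sec:sums}

We now estimate random sums in $\R[G]$ in all representations at once. For $g\in B_{2k}$, fix $x_g,y_g\in B_k$ with $g=x_g^{-1}y_g$. Let $F\subseteq G$ be finite and non-empty, and let $E=FB_k$. Define $P_g$ to be the $E\times E$ matrix with entry $1$ in the positions $(fx_g,fy_g)$, $f\in F$, and $0$ elsewhere. It has at most one $1$ in each row and column. For $\xi\in\R[G]$ supported in $B_{2k}$, let $P_\xi=\sum_g\xi(g)P_g$. Then, for any orthogonal representation $\pi$ and vectors $\alpha,\alpha'$,
\begin{equation}\label{eq:matrix}
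|F|\langle\alpha,\pi(\xi)\alpha'\rangle=\sum_{x,y\in E}P_\xi(x,y)\langle\pi(x)\alpha,\pi(y)\alpha'\rangle.
\end{equation}

\subsection{Independent sums}

We use the rectangular matrix Bernstein inequality. Matrix norms are operator norms.

\begin{theorem*}[{\cite[Theorem 1.6]{Tro12}}]
Let $Z_i$ be finitely many independent random real $n\times n$ matrices with $\E Z_i=0$ and $\|Z_i\|\leq R$. Suppose that $\sum_i\E Z_iZ_i^{T}$ and $\sum_i\E Z_i^{T}Z_i$ have norm at most $\sigma^2$. Then for $t>0$,
$$\PP\Big(\Big\|\sum_iZ_i\Big\|\geq t\Big)\leq2n\exp\Big\{\frac{-t^2/2}{\sigma^2+Rt/3}\Big\}.$$
\end{theorem*}

The next lemma is an analogue for infinite groups of the Alon--Roichman theorem \cite{AR94}, and of its proof by matrix concentration \cite{LR04}. The set $F$ plays the role of a F\o lner set. Taking $F=\{1\}$ would give $|B_k|$ in place of $|B_{4k}|^{1/4}$, which is not enough for groups of intermediate growth.

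\begin{lemma}\label{lem:independent}
Let $Y_1,\dots,Y_N$ be independent copies of a random variable $Y$ with values in $B_{2k}\cup\{0\}\subseteq\R[G]$. For $0<\epsilon\leq1$,
$$\PP\Big(\Big\|\frac1N\sum_iY_i-\E Y\Big\|_{\max}\geq\epsilon\Big)\leq2|B_{4k}|\exp\Big\{-\frac{N\epsilon^2}{12|B_{4k}|^{1/4}}\Big\}.$$
\end{lemma}
\begin{proof}
The four ratios $|B_{(j+1)k}|/|B_{jk}|$, $0\leq j\leq3$, have product $|B_{4k}|$. So we may choose $F=B_{jk}$ and $E=B_{(j+1)k}\subseteq B_{4k}$ with
$$\rho:=|E|/|F|\leq|B_{4k}|^{1/4}.$$
The matrices
$$D=\E[P_YP_Y^T]+\rho^{-1}I,\qquad D'=\E[P_Y^TP_Y]+\rho^{-1}I$$
are diagonal, and each has trace at most $2|F|$. Put $Q_\xi=D^{-1/2}P_\xi D'^{-1/2}$. For unit vectors $\alpha,\alpha'$, the right hand side of \eqref{eq:matrix} is
$$\sum_{x,y}Q_\xi(x,y)\Big\langle\sqrt{D_{xx}}\,\pi(x)\alpha,\sqrt{D'_{yy}}\,\pi(y)\alpha'\Big\rangle\leq\|Q_\xi\|\sqrt{\operatorname{tr}D\operatorname{tr}D'}.$$
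Hence $\|\xi\|_{\max}\leq2\|Q_\xi\|$.

Since $\|D^{-1}\|,\|D'^{-1}\|\leq\rho$, we have $\|Q_Y\|\leq\rho$. In the positive semi-definite order,
$$\E[Q_YQ_Y^T]\leq\rho D^{-1/2}\E[P_YP_Y^T]D^{-1/2}\leq\rho I,$$
and likewise $\E[Q_Y^TQ_Y]\leq\rho I$. Centring only decreases these second moments. We may therefore apply the Bernstein inequality to $Z_i=Q_{Y_i}-\E Q_Y$, with $R=2\rho$, $\sigma^2=N\rho$ and $t=N\epsilon/2$. It bounds the required probability by $2|E|\exp\{-3N\epsilon^2/(32\rho)\}$.
\end{proof}

\subsection{Martingale sums}

The prefactor in Lemma \ref{lem:independent} costs a factor of order $k$ in the number of samples, which we cannot afford in Theorem \ref{thm:B}. We avoid it by combining Grothendieck's inequality with a union bound, as Gu\'edon--Vershynin \cite{GV16} do for sparse random graphs. The inequality (see \cite{Pis12}) states that, for a real matrix $P$ and unit vectors $\alpha_x,\alpha'_y$ in a real Hilbert space,
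$$\sum_{x,y}P(x,y)\langle\alpha_x,\alpha'_y\rangle\leq2\max_{\phi,\psi}\phi^TP\psi,$$
where $\phi,\psi$ range over vectors with entries $\pm1$.

\begin{lemma}\label{lem:martingale}
Let $\eta_1,\dots,\eta_M$ be a martingale difference sequence in $\R[G]$, with each $\eta_i$ supported in $B_n$ and $\|\eta_i\|_1\leq1$. Let $\tau>0$. With probability at least $1-n|S|e^{-\tau}$, every action of $G$ and every point $o$ satisfy
$$\Big\|b_o\Big(\sum_i\eta_i\Big)\Big\|\leq4|S|\,\delta(o)\sqrt M\sum_{t=0}^{n-1}\sqrt{|B_{\lceil t/2\rceil}|+\tau}.$$
\end{lemma}
\begin{proof}
Fix $t<n$ and $s\in S$. Let $k=\lceil t/2\rceil$ and $\xi=\sum_i\partial_{t,s}\eta_i$, and take $F=\{1\}$, so that $E=B_k$. For fixed $\phi,\psi\in\{\pm1\}^{B_k}$, the number $\phi^TP_\xi\psi$ is a sum of $M$ martingale differences bounded by $1$. By Azuma's inequality, it exceeds $2\sqrt{M(|B_k|+\tau)}$ with probability at most $e^{-2(|B_k|+\tau)}$. There are $4^{|B_k|}$ pairs $\phi,\psi$. So by \eqref{eq:matrix} and Grothendieck's inequality,
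$$\|\xi\|_{\max}\leq4\sqrt{M(|B_k|+\tau)}$$
with probability at least $1-e^{-\tau}$. Take a union bound over $t$ and $s$, and apply Lemma \ref{lem:fox}.
\end{proof}

\section{Property (T) in random quotients}\label{sec:proofs}

We first show that a relation $u=v$ which is sampled often enough holds approximately on average. The elements $u$ and $v$ need not be independent.

\begin{lemma}\label{lem:transfer}
Let $\mu$ be the uniform measure on $\Ann_{l,\omega}$, and let $k\geq1$. Let $(u,v)$ be a random pair in $B_{2k}\times B_{2k}$, and let $0<\kappa\leq1$ satisfy
$$\kappa\,\PP(uv^{-1}=g)\leq\mu(g)\qquad\text{for all }g\in G.$$
Let $0<\epsilon\leq1$. With probability at least
$$1-8k|S||B_{4k}|\exp\Big\{-\frac{N\kappa^2\epsilon^2}{192k^2|S|^2|B_{4k}|^{1/4}}\Big\},$$
every action of $G(l,\omega,N)$ and every point $o$ satisfy
$$\|\E[u\cdot o]-\E[v\cdot o]\|\leq\epsilon\delta(o),$$
where the expectations are over $(u,v)$ only.
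\end{lemma}
\begin{proof}
Write $\mu=\kappa\mu_1+(1-\kappa)\mu_2$, where $\mu_1$ is the law of $uv^{-1}$ and $\mu_2$ is a probability measure. We generate the relators independently, as follows. With probability $\kappa$, let $(U_i,V_i)$ be a copy of $(u,v)$ and set $r_i=U_iV_i^{-1}$. Otherwise, set $U_i=V_i=0\in\R[G]$ and draw $r_i$ from $\mu_2$. Each $r_i$ then has law $\mu$. Put
$$\xi=\frac1N\sum_iU_i-\kappa\,\E u,\qquad\xi'=\frac1N\sum_iV_i-\kappa\,\E v.$$
In any action of the quotient we have $b_o(U_i)=b_o(V_i)$ for all $i$, and so
$$\kappa\big(\E[u\cdot o]-\E[v\cdot o]\big)=b_o(\xi')-b_o(\xi).$$
Apply Lemma \ref{lem:independent} to each of the $4k|S|$ sequences $(\partial_{t,s}U_i)_i$ and $(\partial_{t,s}V_i)_i$, where $t<2k$ and $s\in S$. With the stated probability, all the $\|\partial_{t,s}\xi\|_{\max}$ and $\|\partial_{t,s}\xi'\|_{\max}$ are at most $\kappa\epsilon/(4k|S|)$. Lemma \ref{lem:fox} completes the proof.
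\end{proof}

\subsection{Arbitrary groups}

\begin{theorem}\label{thm:uniform}
There is a constant $C$, depending only on $|S|$, such that if $2\leq\omega\leq l$ and $N\geq Cl^5|B_l|^{1/4}$, then $G(l,\omega,N)$ has Property (T) with probability at least $1-e^{-l}$.
\end{theorem}
\begin{proof}
Cut the shortlex word of a uniform element of $S_{l-1}$ as $uv^{-1}$, with $|u|=\lfloor(l-1)/2\rfloor$. Let $k=\lceil l/4\rceil$. For each $s\in S\cup\{1\}$, the elements $su$ and $v$ lie in $B_{2k}$, and $suv^{-1}$ is uniform on $sS_{l-1}\subseteq\Ann_{l,\omega}$. So Lemma \ref{lem:transfer} applies to $(su,v)$, with $\epsilon=1/4$ and
$$\kappa=\frac{|S_{l-1}|}{|B_l|}\geq\frac1{2l(|S|+1)},$$
where we have used \eqref{eq:growth}. Since $|B_{4k}|\leq(|S|+1)^3|B_l|\leq(|S|+1)^{l+3}$, the probability that its conclusion fails for some $s$ is at most
$$\exp\Big\{C_1l-\frac{c_1N}{l^4|B_l|^{1/4}}\Big\},$$
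where $C_1,c_1>0$ depend only on $|S|$. This is at most $e^{-l}$ if $C$ is large.

Suppose that the conclusion holds for every $s$. Given an action and a point $o$, put $q=\E[u\cdot o]$. The points $s\cdot q$, $s\in S\cup\{1\}$, all lie within $\delta(o)/4$ of $\E[v\cdot o]$. Hence $\delta(q)\leq\delta(o)/2$. As $\|q-o\|\leq l\delta(o)$, Lemma \ref{lem:criterion} gives Property (T).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} i)]
If $G$ is not virtually nilpotent, then $\log|B_l|/\log l\to\infty$, by Gromov's theorem on polynomial growth in the form due to van den Dries--Wilkie \cite{DW84}. So $|B_l|^d\geq Cl^5|B_l|^{1/4}$ for large $l$, and Theorem \ref{thm:uniform} applies.

Now let $G$ be virtually nilpotent, so that $|B_{2l}|=O(|B_l|)$ \cite{Bas72}. Let $K$ be a normal subgroup of infinite index. The ball $B_l$ meets at least $l+1$ cosets of $K$, so
$$|\Ann_{l,\omega}\cap K|\leq|B_{2l}|/(l+1)=O(|B_l|/l).$$
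Choose $s\in S\setminus K$. For each $x\in S_{l-1}$, at least one of $x$ and $sx$ lies outside $K$, so
$$|\Ann_{l,\omega}\setminus K|\geq\frac{|S_{l-1}|}2\geq\frac{|B_l|}{4l(|S|+1)}.$$
A random relator therefore avoids $K$ with probability at least some $c>0$, independent of $K$, $l$ and $\omega$.

Let $\Gamma_i=G/\ncl{r_1,\dots,r_i}$. If $\Gamma_i$ is infinite, take $K$ to be the preimage of its maximal finite normal subgroup. With conditional probability at least $c$ we have $r_{i+1}\notin K$. In that case the kernel of $\Gamma_i\to\Gamma_{i+1}$ is infinite, and the Hirsch length drops. Since $N\to\infty$, the group $\Gamma_N$ is a.a.s. finite, and so has Property (T).
\end{proof}

\subsection{Groups of exponential growth}

\begin{proof}[Proof of Theorem \ref{thm:A} ii)]
Take the ray and the triples from Lemma \ref{lem:ray}. Let $T=\{g_ig_i'^{-1}\}_i$ and $n=\lfloor l/2\rfloor$. For each $i$ and each $g\in\{g_i,g_i'\}$, consider the pair
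$$u=g^{-1}x_n,\qquad v_i=x_{l-\beta_i}^{-1}x_n.$$
For large $l$, both entries lie in $B_{2k}$ for some $k=l/4+O(1)$, and $uv_i^{-1}=g^{-1}x_{l-\beta_i}$ lies in $S_l$. This product takes each value with probability at most $e^{-\h l+o(l)}$, whereas each element of $S_l$ has $\mu$-measure at least $1/|B_l|=e^{-\h l-o(l)}$. So Lemma \ref{lem:transfer} applies with $\kappa=e^{-o(l)}$ and $\epsilon=\epsilon_T/2$. Its conclusion fails with probability at most
$$\exp\big\{O(l)-e^{(d-1/4)\h l-o(l)}\big\},$$
and so a.a.s. it holds for all of these finitely many pairs.

Given an action of the quotient and a point $o$, put $q=\E[x_n\cdot o]$. Both $g_i^{-1}\cdot q$ and $g_i'^{-1}\cdot q$ lie within $\epsilon_T\delta(o)/2$ of $\E[v_i\cdot o]$. Hence
$$\|g_ig_i'^{-1}\cdot q-q\|=\|g_i'^{-1}\cdot q-g_i^{-1}\cdot q\|\leq\epsilon_T\delta(o).$$
As $\|q-o\|\leq l\delta(o)$, we conclude by Lemma \ref{lem:criterion}.
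\end{proof}

\subsection{Hyperbolic groups}

To gain a factor of $l$, we use each relator at linearly many base points. The resulting samples are dependent, but they can be ordered to form martingales.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We keep the notation of Section \ref{sec:automaton}. Take $m$ and $A$ from Lemma \ref{lem:loops}, and let $T=A^{-1}A$. All constants below depend only on $G$, $S$ and these choices, and $l$ is assumed large.

Let $t_0$ be the length of some path from $z_0$ to $z$, and put $t_j=t_0+jm$. Let $J$ be the number of $j\geq0$ with $t_{j+1}\leq l/4$, so that $J=l/(4m)+O(1)$. For $0\leq j<J$, call $(i,j)$ a \emph{site} if $|r_i|=l$ and the path from $z_0$ reading $r_i$ is at $z$ at times $t_j$ and $t_{j+1}$. The subword read between these times is the \emph{block} $a_{ij}\in A$.

By the Perron--Frobenius theorem, there is $c>0$ such that, for all $j,n\geq0$, there are at least $ce^{\h jm}$ loops of length $jm$ at $z$ and at least $ce^{\h n}$ paths of length $n$ from $z$. So $(i,j)$ is a site with probability at least
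$$c^2e^{\h jm}e^{\h(l-t_{j+1})}/|B_l|\geq c_0$$
for some constant $c_0>0$. The total number $M$ of sites is a sum of $N$ independent variables, each with values in $[0,J]$ and mean at least $c_0J$. By Hoeffding's inequality, a.a.s.
\begin{equation}\label{eq:sites}
M\geq c_0NJ/2.
\end{equation}

Condition on the set of sites and on all letters of the relators outside the blocks, and assume \eqref{eq:sites}. Replacing a block by any element of $A$ gives another shortlex word of length $l$, and does not change these data. Hence the blocks are conditionally independent and uniform in $A$.

For a site $(i,j)$, write the cyclic permutation of $r_i$ that starts with this block as
$$a_{ij}\,u_{ij}\,v_{ij}^{-1},$$
where $u_{ij}$ has $\lfloor l/2\rfloor$ letters. Then $a_{ij}u_{ij}=v_{ij}$ in the quotient. All blocks lie in the first quarter of $r_i$. So $u_{ij}$ depends only on the blocks $a_{ij'}$ with $j'>j$, and $v_{ij}$ only on those with $j'<j$.

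For $a\in A$, let $\theta^a_{ij}=\mathbf 1_{\{a_{ij}=a\}}-1/|A|$, and consider the following sums over the sites:
$$\xi_a=\sum_{(i,j)}\theta^a_{ij}\,au_{ij},\qquad\xi'_a=\sum_{(i,j)}\theta^a_{ij}\,v_{ij}.$$
Reveal the blocks one at a time, relator by relator. If we do so in decreasing order of $j$, then $u_{ij}$ is known before $a_{ij}$ is revealed, so the terms of $\xi_a$ form a martingale difference sequence. If we use increasing order of $j$, then so do the terms of $\xi_a'$. All terms have $\|\cdot\|_1\leq1$ and are supported in $B_n$, where $n=\lfloor l/2\rfloor+m$. By Coornaert's bound,
$$\sum_{t=0}^{n-1}\sqrt{|B_{\lceil t/2\rceil}|+l}=O(e^{\h l/8}).$$
We apply Lemma \ref{lem:martingale}, with $\tau=l$, to each of these $2|A|$ sums. With conditional probability $1-O(le^{-l})$, we have
\begin{equation}\label{eq:small}
\|b_o(\xi_a)\|+\|b_o(\xi_a')\|\leq C_2\sqrt M\,e^{\h l/8}\delta(o)
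\end{equation}
for all $a\in A$, all actions of $G$ and all points $o$, where $C_2$ is a constant.

Given an action of the quotient and a point $o$, put
$$q=\frac1M\sum_{(i,j)}u_{ij}\cdot o,\qquad p=\frac1M\sum_{(i,j)}v_{ij}\cdot o.$$
Since $au_{ij}\cdot o=v_{ij}\cdot o$ whenever $a_{ij}=a$,
$$b_o(\xi_a)-b_o(\xi_a')=\sum_{(i,j)}\theta^a_{ij}(au_{ij}\cdot o-v_{ij}\cdot o)=-\frac M{|A|}(a\cdot q-p).$$
By \eqref{eq:sites} and \eqref{eq:small}, there is a constant $C_3$ such that, for all $a\in A$,
$$\|a\cdot q-p\|\leq C_3\Big(\frac{e^{\h l/4}}{lN}\Big)^{1/2}\delta(o).$$
Take $C=(2C_3/\epsilon_T)^2$. If $N\geq Ce^{\h l/4}/l$, then for all $a,a'\in A$,
$$\|a^{-1}a'\cdot q-q\|=\|a'\cdot q-a\cdot q\|\leq\epsilon_T\delta(o).$$
Since $\|q-o\|\leq l\delta(o)$, the quotient has Property (T) by Lemma \ref{lem:criterion}.
\end{proof}

\end{document}
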